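\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{indentfirst}

\def\CC{{\mathbb{C}}}\def\NN{{\mathbb{N}}}\def\RR{{\mathbb{R}}}
\def\TT{{\mathbb{T}}}\def\ZZ{{\mathbb{Z}}}
\def\cA{{\mathcal{A}}}\def\cN{{\mathcal{N}}}
\def\re{\mathop{\rm Re}\nolimits}
\let\leq=\leqslant \let\geq=\geqslant
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Asymptotics of the norms of powers\\ in the Wiener algebra of several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\emph{{\bf Abstract.} We prove that the Wiener norms of the powers of any non-zero
real-analytic function $f$ on a torus satisfy
$\|f^n\|_A=(G(n)+o(1))\,\|f\|_\infty^n\,n^a(\log n)^b$, where $a$ is rational, $b$ is a
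non-negative integer, and $G$ is almost periodic and bounded away from zero. No
non-degeneracy is assumed. A law of the same form holds for matrix-valued functions and for
the $\ell^p$ norms of the coefficients, $1\leq p<\infty$. It gives the exact loss of a
composition operator with polynomial symbol on the Wiener-Dirichlet algebra. These results
come from a general theorem on $L^p$ norms of oscillatory integrals, which also shows that the
critical integrability exponent of the Fourier transform of a subanalytic measure is rational.}
\bigskip

\noindent 2020 Mathematics Subject Classification -- primary: 42B05, 42B20;
secondary: 47B33, 30B50, 32B20, 65M12

\section{Introduction}

For a continuous function $f$ on $\TT^d=(\RR/2\pi\ZZ)^d$ and $1\leq p<\infty$, put
\[
\|f\|_{A_p}=\Big(\sum_{k\in\ZZ^d}|\widehat f(k)|^p\Big)^{1/p}.
\]
For $p=1$ this is the norm $\|f\|_A$ of the Wiener algebra. The counterpart for Dirichlet
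series is the Wiener-Dirichlet algebra $\cA^+$, normed by
$\|\sum a_nn^{-s}\|_{\cA^+}=\sum|a_n|$. Bayart, Finet, Li and Queff\'elec \cite{BFLQ} showed that
the composition operator $C_\phi$ with symbol $\phi(s)=c_0s+\varphi(s)$ is bounded on $\cA^+$
exactly when the sequence $\|n^{-\phi}\|_{\cA^+}$ is bounded, and compact exactly when it
tends to $0$; see \cite{LQR} for later work. If the Dirichlet series $\varphi\in\cA^+$ involves
only $d$ primes $p_1,\dots,p_d$, Bohr's substitution $p_j^{-s}\mapsto e^{i\theta_j}$ turns it into a
function $P$ on $\TT^d$, and
\begin{equation}\label{bohr}
\|n^{-\phi}\|_{\cA^+}=\|e^{-tP}\|_A,\qquad t=\log n .
\end{equation}
The underlying question is therefore the size of $\|f^n\|_A$. The same quantity is the norm
on $\ell^\infty(\ZZ^d)$ of $n$ steps of the difference scheme with symbol $f$.

Let $f$ be real-analytic, with $\|f\|_\infty=1$. In one variable the answer is classical:
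\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item Thom\'ee \cite{T} and Newman \cite{N} determined when $\|f^n\|_A$ is bounded.
\item If $|f|\not\equiv1$, Hedstrom \cite{H1} proved that $\|f^n\|_A\asymp n^a$, where $a$ is the
largest value of $\frac12(1-j/k)$ over the maximum points of $|f|$. Here $j$ is the degree of the
first non-affine term of $\log f$, and $k$ is the order of vanishing of $\log|f|$.
\item If $|f|\equiv1$ and $f$ is not a multiple of a character, then $\|f^n\|_A\asymp\sqrt n$
(see \cite{K}). For a Blaschke factor, Girard \cite{G} found an asymptotic equivalent, and Szehr and
Zarouf \cite{SZ} found the order of $\|f^n\|_{A_p}$; it is $(\log n/n)^{1/4}$ when $p=4$.
\end{enumerate}
In several variables, the published results that we know concern special classes of functions:
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\setcounter{enumi}{3}
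\item If $f=e^{ig}$, with $g$ real and $\det g''\not\equiv0$, then
$\|f^n\|_{A_p}\asymp n^{d(1/p-1/2)}$ for $p<2$ (Hedstrom \cite{H2}, Lebedev \cite{L}).
\item Sufficient conditions for boundedness are due to Schreiber \cite{S}, Heiberg \cite{He},
and Randles and Saloff-Coste \cite{RS}. When $\log f$ has a positive homogeneous leading part at
the maximum points of $|f|$, there are also local limit theorems \cite{RS,ARV}.
\end{enumerate}

Each of these results uses a local model for $\log f$ near the set where $|f|=1$. For $d\geq2$
this set may have positive dimension and arbitrary analytic singularities, and no list of models
is available. As far as we know, even the existence of $\lim\log\|f^n\|_A/\log n$ has not been
established in general. We prove an asymptotic formula valid without any such model.

\begin{theorem}\label{main}
Let $F\colon\TT^d\to M_r(\CC)$ be real-analytic, and suppose that the maximum $\rho$ of the
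spectral radius of $F(\theta)$ is positive. Let $1\leq p<\infty$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item There is an almost periodic sequence $G$, with $\inf G>0$, such that
\begin{equation}\label{law}
\|F^n\|_{A_p}=\big(G(n)+o(1)\big)\,\rho^n\,n^{a(p)}(\log n)^{b(p)}\qquad(n\to\infty).
\end{equation}
Here $b(p)\in\NN_0+p^{-1}\NN_0$, and $a(p)=\max_i(a_i+a_i'/p)$ for finitely many rational
numbers $a_i,a_i'$ depending only on $F$.
\item If $F=e^{-P}$ with $P$ real-analytic, then (\ref{law}) holds for $F^n=e^{-nP}$ as
$n\to\infty$ through real values, with an almost periodic function $G$ on $\RR$ such that $\inf G>0$.
\end{enumerate}
\end{theorem}

In particular $a(1)$ is rational and $b(1)$ is an integer. The matrix case covers systems and
multistep schemes. Neither the logarithm nor the factor $G$ can be omitted, and the theorem is
false for $C^\infty$ functions. Our proof obtains the exponents from a resolution of
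singularities; it does not give them in closed form.

A single oscillatory integral with analytic phase has an expansion in powers and logarithms
(see \cite{AGV}), and Cluckers, Comte, Miller, Rolin and Servi \cite{CCMRS} have developed the
theory with parameters. The classes of functions that occur there are algebras, which makes them
suitable for even integers $p$, but they are not stable under taking absolute values. We get
around this by comparing an oscillatory integral, \emph{in both directions}, with a
non-oscillating function. The upper bound uses an idea of Basu, Guo, Zhang and Zorin-Kranich
\cite{BGZZ}: o-minimality bounds the number of changes of monotonicity of a suitable transform of
the integral. We apply it to a transform that gives little weight to small frequencies, so that
the estimate can be reversed on average.

Section 2 contains the general theorem on norms of oscillatory integrals. In Section 3 we deduce
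Theorem \ref{main}, show that only finitely many growth laws occur in a given degree, and give
examples. Section 4 returns to composition operators, and Section 5 lists some open questions.
\smallskip

We write $\NN_0=\{0,1,\dots\}$, and $|\cdot|$ denotes the operator norm on matrices. The symbols
$\lesssim$ and $\asymp$ denote inequalities up to constant factors. A function $g$ of a real or integer
variable is \emph{asymptotically almost periodic} if $g=G+o(1)$ at $+\infty$, with $G$ almost periodic
in the sense of Bohr. Since $\sup|G|=\limsup_{t\to\infty}|G(t)|$, the function $G$ is unique,
and this class is closed for the seminorm $\limsup_{t\to\infty}|g(t)|$.

\section{Norms of oscillatory integrals}

\subsection{Tools from tame geometry}

\emph{Subanalytic} will always mean globally subanalytic, that is, definable in the structure
$\RR_{\rm an}$. Semialgebraic functions are subanalytic, as are restrictions of real-analytic functions to
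compact cubes, and the class is stable under algebraic operations and composition. A
\emph{constructible} function is a finite sum of finite products of subanalytic functions and of
logarithms of positive subanalytic functions. \emph{Definable} will mean definable in the
o-minimal structure $\RR_{\rm an,exp}$ \cite{DM}; constructible functions are definable. For complex
or matrix values, these terms apply to each real coordinate. We use three known facts.
\medskip

\noindent{\bf (T1) Integration} \cite{CLR,CM1}. If $g(x,y)$ is constructible, and integrable in $y$ for
every $x$, then $\int g(x,y)\,dy$ is constructible. The same is true of the larger algebra obtained by
adjoining real powers of positive subanalytic functions \cite{CCRS}, whose members are still definable.
This extension is needed only for irrational $p$.
\medskip

\noindent{\bf (T2) Monotonicity} \cite{D}. Near $+\infty$, a real definable function of one variable is $C^2$
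and monotone, and its derivative is definable. In a definable family of subsets of $\RR$, the number of components
is bounded and their endpoints are definable. Consequently, in a definable family of $C^1$ functions $h$ on
$\RR$, each real coordinate has a bounded number of intervals of monotonicity, and so
\begin{equation}\label{BV}
\int_{\{|h|\leq\eta\}}|h'(u)|\,du\leq C\eta\qquad(\eta>0),
\end{equation}
where $C$ depends only on the family. In particular $\int|h'|\leq C\sup|h|$.
\medskip

\noindent{\bf (T3) Rectilinearization} \cite[Theorem 1.5]{CM2}. Let finitely many subanalytic functions be given on
a subanalytic set $Z\subseteq\RR^n$. Up to a subanalytic null set, $Z$ is a finite disjoint union of images
of subanalytic, analytic diffeomorphisms, called \emph{charts}, with the following properties. Each is defined
for $(v,z)\in B\times(0,1)^k$, where $B\subseteq\RR^{n-k}$ is bounded, open and connected. In a chart, the Jacobian and
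each of the given functions is either zero or of the form $z^\gamma U(v,z)$, where $U$ is analytic and
zero-free near $\overline B\times[0,1]^k$. The exponents are rational, and after a power substitution we take
$\gamma\in\ZZ^k$. If the data depend subanalytically on parameters, these exponents range over a finite set.

\subsection{General results}

Let $Y\subseteq\RR^m$ be bounded and subanalytic. A \emph{Laplace integral} on $Y$ is a finite sum $I(t,y)$ of terms
\[
t^j\int_XA(y,x)\,e^{-t\Phi(y,x)}\,dx\qquad(t>0,\ y\in Y),
\]
where $j\in\NN_0$, $X$ is a bounded subanalytic set, $A$ is a bounded subanalytic function with scalar or matrix
values, and $\Phi$ is a subanalytic function with $\re\Phi\geq0$. The scalar Laplace integrals form an algebra,
stable under conjugation, which contains $e^{it\ell\cdot y}$ for every $\ell\in\RR^m$.

\begin{theorem}\label{general}
Let $I$ be a Laplace integral, and suppose that $\|I(t,\cdot)\|_{L^1(Y)}$ is not $O(t^{1-N})$ as $t\to\infty$,
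for some integer $N\geq1$. For $1\leq p<\infty$ there are exponents $a(p),b(p)$, of the form described in
Theorem \ref{main}, such that for every $\ell\in\RR^m$
\[
\int_Y|I(t,y)|^p\,e^{it\ell\cdot y}\,dy=\big(G_\ell(t)+o(1)\big)\big(t^{a(p)}(\log t)^{b(p)}\big)^p
\qquad(t\to\infty),
\]
where $G_\ell$ is almost periodic and $G_0\not\equiv0$.
\end{theorem}

The proof needs three lemmas. For $n\in\NN_0$, $T>0$ and $u\in\RR$, set
\[
h_n(T,y,u)=\int_0^\infty I(sT,y)\,s^ne^{-s-isu}\,ds,\qquad
R_n(T,y)=\int_0^\infty|I(sT,y)|\,s^ne^{-s}\,ds .
\]
The first lemma says that the values of $I$ are controlled by its averages.

\begin{lemma}\label{reverse}
The function $h_n$ is constructible. With constants independent of $s,T>0$ and $y\in Y$,
\begin{equation}\label{rev}
s^{n+1}e^{-s}|I(sT,y)|\lesssim\int_\RR|h_{n+1}(T,y,u)|\,du
\lesssim\sup_u|h_n(T,y,u)|\leq R_n(T,y).
\end{equation}
\end{lemma}

\noindent{\bf Proof.} By Fubini's theorem, $h_n$ is a finite sum of terms
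\[
(n+j)!\;T^j\int_X\frac{A(y,x)}{(1+iu+T\Phi(y,x))^{n+j+1}}\,dx .
\]
The integrand is bounded and subanalytic, so $h_n$ is constructible by (T1). Since
$\partial_uh_n=-ih_{n+1}$, the second inequality follows from (\ref{BV}). Thus $h_{n+1}$ is integrable in $u$,
and Fourier inversion gives the first. The third is immediate.\hfill$\square$
\medskip

The second lemma concerns absolute values of constructible functions.

\begin{lemma}\label{constr}
Let $Z\subseteq\RR^m$ be subanalytic, possibly unbounded, let $M$ be a real constructible function on
$(2,\infty)\times Z$, and let $q>0$. Write
$[g]_\tau=\int_\tau^{2\tau}\!\int_Z|g(T,y)|^q\,dy\,dT/T$. Suppose that $[M]_\tau$ is finite for every
$\tau\geq2$, and non-zero for arbitrarily large $\tau$. Then:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $[M]_\tau\asymp\tau^{-\alpha}(\log\tau)^\beta$ for large $\tau$, where $\beta\in\NN_0+q\NN_0$ and
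$\alpha=\min_i(q\gamma_i+\nu_i)/\kappa_i$ for finitely many integers $\gamma_i$, $\nu_i$ and $\kappa_i>0$
independent of $q$.
\item There is a subanalytic function $M^*(T,L,y)\geq0$ such that $M^*(T,\log T,y)$ majorizes $|M(T,y)|$ and
satisfies the same estimate as in (i).
\item If $M$ varies in a constructible family and $q$ is fixed, the numbers $\kappa_i$ and $\beta$ remain bounded.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} Apply (T3) to $1/T$ and to the subanalytic functions from which $M$ is built. In each chart,
\[
T^{-1}=z^\kappa U(v,z),\qquad \frac{dT}T\,dy\asymp z^\nu\,dv\,\frac{dz}z,\qquad
M=z^\gamma\sum_lB_l(v,z)(\log z)^l,
\]
where $dz/z=\prod dz_i/z_i$, the sum is over finitely many $l\in\NN_0^k$, the $B_l$ are analytic near
$\overline B\times[0,1]^k$, and $\kappa_i\geq0$.

On charts where $M\equiv0$, take $M^*=0$. The null set, and the charts with $\kappa=0$, do not contribute for large
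$\tau$. There we take for $M^*$ any subanalytic majorant of $|M|$; one exists because $|\log g|\leq g+1/g$. It is
enough to treat each remaining chart separately and add the results. We choose $\gamma$ maximal, so that for each $i$
some $B_l$ is not identically zero on $\{z_i=0\}$.

For $\Sigma\subseteq\{1,\dots,k\}$, let $e(\Sigma)$ be the largest value of $\sum_{i\in\Sigma}l_i$ among those $l$
for which $B_l$ is not identically zero on $\{z_\Sigma=0\}$. If there is no such $l$, we discard $\Sigma$. Singletons
are never discarded.

Let $\Sigma\neq\emptyset$ and put $x=-\log z_\Sigma$. Setting $z_\Sigma=0$ in the coefficients $B_l$ turns
$\sum B_l(\log z)^l$ into a polynomial in $x$. Its homogeneous part of degree $e(\Sigma)$ is not identically zero,
because monomials in $\log z$ are linearly independent over the functions analytic up to the boundary. Hence there
are a compact box $K$ of the other variables, and a cone $\Gamma$ with compact base in $(0,\infty)^\Sigma$, both with
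non-empty interior, such that
\begin{equation}\label{low}
|M|\gtrsim z^\gamma|x|^{e(\Sigma)}\qquad\text{for }(v,z_{\Sigma^c})\in K,\ x\in\Gamma,\ |x|\text{ large}.
\end{equation}
Indeed, on $\Gamma$ the error made by setting $z_\Sigma=0$ is exponentially small in $|x|$.

If $\kappa_i=0$, take $\Sigma=\{i\}$. Then $T$ is bounded on the region (\ref{low}), and the finiteness of
$[M]_\tau$ forces $q\gamma_i+\nu_i>0$. Now define
\[
\alpha=\min_{\kappa_i>0}\frac{q\gamma_i+\nu_i}{\kappa_i},\qquad
\delta_i=q\gamma_i+\nu_i-\alpha\kappa_i\geq0,\qquad S=\{i:\delta_i=0\},
\]
\[
\beta=\max_{\emptyset\neq\Sigma\subseteq S}\big(|\Sigma|-1+q\,e(\Sigma)\big)\geq0 .
\]
The set $S$ is non-empty, $\kappa_i>0$ for $i\in S$, and $z^{q\gamma+\nu}\asymp T^{-\alpha}z^\delta$.

Choose $\Sigma$ attaining $\beta$. For each point of $K$, the set of $x\in\Gamma$ with $\tau\leq T\leq2\tau$ has
measure $\gtrsim(\log\tau)^{|\Sigma|-1}$, and $|x|\asymp\log\tau$ there. So (\ref{low}) gives
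$[M]_\tau\gtrsim\tau^{-\alpha}(\log\tau)^\beta$.

For the upper bound, let $\epsilon_i$ be the operation of setting $z_i=0$, and expand
\[
B_l=\sum_{\Sigma\subseteq S}\ \prod_{i\in\Sigma}\epsilon_i\prod_{i\in S\setminus\Sigma}(1-\epsilon_i)\,B_l .
\]
The term indexed by $\Sigma$ is $O(\prod_{i\in S\setminus\Sigma}z_i)$. It vanishes if $\Sigma$ was discarded or if
$\sum_{i\in\Sigma}l_i>e(\Sigma)$. Also $|\log z_i|\lesssim\log T$ for $i\in S$. Thus, for any rational $\eta>0$, we
have $|M|\leq M^*$ at $L=\log T$, where
\[
M^*=C\,z^\gamma\sum_{\Sigma\subseteq S}L^{e(\Sigma)}\prod_{i\in S\setminus\Sigma}z_i\prod_{i\notin\Sigma}z_i^{-\eta}.
\]
This function is subanalytic. If $\eta$ is small, there is $\delta'>0$ such that
\[
(M^*)^q\,\frac{dT}T\,dy\lesssim T^{-\alpha}\sum_{\Sigma\subseteq S}L^{qe(\Sigma)}
\prod_{i\notin\Sigma}z_i^{\delta'}\;dv\,\frac{dz}z .
\]
For $\Sigma\neq\emptyset$ and fixed $(v,z_{\Sigma^c})$, the condition $\tau\leq T\leq2\tau$ confines
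$\log z_\Sigma$ to a set of measure $O((\log\tau)^{|\Sigma|-1})$. The remaining integral converges. The term
$\Sigma=\emptyset$ contributes $O(\tau^{-\alpha})$. This proves (i) and (ii). Part (iii) follows from the last sentence
of (T3), since the degree of $M$ in the logarithms is bounded.\hfill$\square$
\medskip

The third lemma is the source of almost periodicity.

\begin{lemma}\label{ap}
Let $J_T(s)$ be continuous in $s>0$, with $|J_T(s)|\leq Cs^{-k}e^{ks}$ for all large $T$, where $k\in\NN_0$. Suppose that
\[
H_T(u)=\int_0^\infty J_T(s)\,s^ke^{-(k+1)s}e^{-isu}\,ds
\]
is a definable function of $(T,u)$. Then, for every real $c$, the function
$t\mapsto\int_1^2J_{t/s}(s)\,s^c\,ds$ is asymptotically almost periodic.
\end{lemma}

\noindent{\bf Proof.} The functions $H_T$, $H_T'$, $H_T''$ are uniformly bounded. By (\ref{BV}), $H_T'$ and $H_T''$ are
also bounded in $L^1(\RR)$, and Fourier inversion gives
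\[
J_T(s)=-\frac{e^{(k+1)s}}{2\pi s^{k+2}}\int_\RR H_T''(u)\,e^{isu}\,du .
\]
Fix $\eta>0$. By (\ref{BV}), the set $\{|H_T'|\leq\eta\}$ contributes $O(\eta)$ to this integral. Its complement has
measure $O(1/\eta)$. For large $T$ it consists of a fixed number of intervals $(u_j(T),u_j(T)+l_j(T))$, with $u_j$ and
$l_j$ definable. The functions
\[
x\longmapsto H_T''(u_j(T)+x)\,{\bf 1}_{(0,l_j(T))}(x)
\]
are uniformly bounded and supported in a fixed interval. By (T2) they converge for each $x$ as $T\to\infty$, so they
converge in $L^1$. Hence there are smooth functions $\psi_j$ such that, uniformly for $1\leq s\leq2$,
\[
J_T(s)\,s^c=\sum_je^{isu_j(T)}\psi_j(s)+O(\eta)+o(1),
\]
where the constant in $O(\eta)$ is independent of $\eta$.

It remains to study $\int_1^2e^{isu(t/s)}\psi(s)\,ds$ for a definable function $u$. The derivative of the phase is
$w(t/s)$, where $w(T)=u(T)-Tu'(T)$. By (T2), $w$ is eventually monotone. If $|w|\to\infty$, the integral tends to $0$ by
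van der Corput's first derivative test. Otherwise $w$ has a finite limit $w_\infty$. Since $(u/T)'=-w/T^2$, we then have
$u(T)=\lambda T+w_\infty+o(1)$ for some real $\lambda$, and the integral equals
\[
e^{i\lambda t}\int_1^2e^{isw_\infty}\psi(s)\,ds+o(1).
\]
So the function in the statement is within $O(\eta)+o(1)$ of a trigonometric polynomial, for every
$\eta>0$.\hfill$\square$
\bigskip

\noindent{\bf Proof of Theorem \ref{general}.} Write $\cN(t)=\|I(t,\cdot)\|_{L^p(Y)}$.
\smallskip

\noindent\emph{Step 1: the upper bound.} With $|\cdot|_2$ the Euclidean norm of the entries, put
\[
M(T,y)=\int_0^\infty|I(sT,y)|_2^2\;s^{2N}e^{-s}\,ds .
\]
It is constructible, by Lemma \ref{reverse} applied to $|I|_2^2$. The Cauchy-Schwarz inequality gives
$R_N\leq M^{1/2}$, so by (\ref{rev})
\begin{equation}\label{env1}
|I(sT,y)|\lesssim s^{-N-1}e^s\,M(T,y)^{1/2}\qquad(s,T>0).
\end{equation}
Applying (\ref{rev}) with $(N-1,4T,s/4)$ in place of $(n,T,s)$ gives
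$s^Ne^{-s/4}|I(sT,y)|\lesssim R_{N-1}(4T,y)$. Therefore, in the other direction,
\begin{equation}\label{env2}
M(T,y)^{1/2}\lesssim R_{N-1}(4T,y).
\end{equation}

Take $Z=Y$ and $q=p/2$ in Lemma \ref{constr}. The numbers $[M]_t$ are finite, and $\cN(t)^p\lesssim[M]_t$ by
(\ref{env1}). Since $Y$ is bounded, $\cN(t)$ is not $O(t^{1-N})$. So the lemma applies. Put $a=-\alpha/p$,
$b=\beta/p\geq0$ and $W(t)=t^a(\log t)^b$. Then
\begin{equation}\label{upper}
[M]_t\asymp W(t)^p,\qquad\cN(t)\lesssim W(t),\qquad a\geq1-N .
\end{equation}
Because $M$ does not depend on $p$, the exponent $a=a(p)$ has the announced form.
\smallskip

\noindent\emph{Step 2: the upper bound is attained.} For $n\geq N-1$, Minkowski's inequality and (\ref{upper}) give
\begin{equation}\label{mink}
\|R_n(T,\cdot)\|_{L^p(Y)}\leq\int_0^\infty\cN(sT)\,s^ne^{-s}\,ds\lesssim W(T).
\end{equation}
Indeed, the range $sT\leq2$ contributes $O(T^{-N})=o(W(T))$. In the remaining range
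$W(sT)\leq s^a(1+\log^+s)^b\,W(T)$, and $n+a\geq0$. If $\cN$ were $o(W)$, dominated convergence would improve
(\ref{mink}) to $o(W(T))$, and (\ref{env2}) would give $[M]_t=o(W(t)^p)$. This contradicts (\ref{upper}). Hence
$\cN$ is not $o(W)$.
\smallskip

\noindent\emph{Step 3: the asymptotic formula.} Choose $C_1\geq1$ and $j\in\NN_0$ with $M^{1/2}\leq C_1T^j$ for $T>2$. The function
\[
E(T,L,y)=\min\big(M^*(T,L,y)^{1/2}+T^{-N},\ C_1T^j\big)
\]
is subanalytic and lies between $T^{-N}$ and $C_1T^j$. Put $E_T(y)=E(T,\log T,y)$, so that $M^{1/2}\leq E_T$. The
function $W(T)^{-p}\int_YE_T^p\,dy$ is definable by (T1), hence eventually monotone. Its averages over $[\tau,2\tau]$ are
bounded by Lemma \ref{constr}(ii). Thus
\begin{equation}\label{Ebound}
\int_YE_T^p\,dy\lesssim W(T)^p\qquad\text{for all large }T .
\end{equation}

By (\ref{env1}), $|I(sT,y)|\leq C_2E_T(y)$ for $1\leq s\leq2$. Given $\eta>0$, choose a polynomial $Q$ in the entries of
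$\zeta$ and their conjugates such that $\big||\zeta|^p-Q(\zeta)\big|\leq\eta$ for $|\zeta|\leq C_2$. Set
\[
J_T(s)=W(T)^{-p}\int_YE_T(y)^p\;Q\Big(\frac{I(sT,y)}{E_T(y)}\Big)\,e^{isT\ell\cdot y}\,dy .
\]
By (\ref{env1}) and (\ref{Ebound}), $|J_T(s)|\lesssim s^{-k}e^{ks}$ for some $k$ and all $s>0$.

We check that the function $H_T$ of Lemma \ref{ap} is definable. A monomial of $Q$ of degree $n$ contributes to the
integrand of $J_T$ a term $E_T^{p-n}\,\widetilde I(sT,y)$, where $\widetilde I$ is a Laplace integral. By Lemma
\ref{reverse} and a rescaling of $s$, the integral of $\widetilde I(sT,y)$ against $s^ke^{-(k+1)s-isu}\,ds$ is constructible
in $(T,y,u)$; it is also bounded in $y$. We multiply it by $E(T,L,y)^{p-n}$, integrate in $y$ by (T1), set $L=\log T$, and
divide by $W(T)^p$. The result is definable.

For $t=sT$ with $1\leq s\leq2$, the choice of $Q$ and (\ref{Ebound}) give
\[
W(t)^{-p}\int_Y|I(t,y)|^pe^{it\ell\cdot y}\,dy=J_{t/s}(s)\,s^{-pa}+O(\eta)+o(1),
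\]
uniformly in $s$. The left side does not depend on $s$. Integrating over $1\leq s\leq2$, applying Lemma \ref{ap} and
letting $\eta\to0$, we see that it equals $G_\ell(t)+o(1)$ with $G_\ell$ almost periodic. By Step 2, $G_0\not\equiv0$.
\smallskip

\noindent\emph{Step 4: the power of the logarithm.} So far we only know that $b\in\frac12\NN_0+\frac1p\NN_0$. To remove
the half-integers we use $h_N$, which is linear in $I$. We claim that
\begin{equation}\label{linear}
\|h_N(T,\cdot,\cdot)\|_{L^p(Y\times\RR)}\asymp W(T).
\end{equation}
By (\ref{rev}), the $L^1$ and $L^\infty$ norms of $h_N(T,y,\cdot)$ are $O(R_{N-1}+R_N)$. So is its $L^p$ norm, and
(\ref{mink}) gives the upper bound. Next, $2^{-N-1}h_N(T/2,y,u/2)$ is the convolution of $h_N(T,y,\cdot)$ with the Poisson
kernel $1/(\pi(1+u^2))$. By H\"older's inequality and (\ref{rev}),
\[
|I(t,y)|\lesssim\sup_u|h_N(T/2,y,u)|\lesssim\|h_N(T,y,\cdot)\|_{L^p(\RR)}\qquad(T\leq t\leq2T).
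\]
Since $G_0$ is almost periodic and non-zero, $\sup_{[T,2T]}\cN\gtrsim W(T)$ for large $T$. This proves (\ref{linear}).
Now apply Lemma \ref{constr}, with $Z=Y\times\RR$ and $q=p$, to those real coordinates of $h_N$ that do not vanish almost
everywhere for large $T$. We obtain $pb\in\NN_0+p\NN_0$, as required.\hfill$\square$
\bigskip

Here is a first application.

\begin{corollary}\label{tarry}
Let $X$ be a bounded subanalytic set, and let $g\colon X\to\CC$ and $\Psi\colon X\to\RR^m$ be subanalytic, with $g$ bounded.
Put $\widehat\mu(\xi)=\int_Xg(x)e^{-i\xi\cdot\Psi(x)}\,dx$. Then the set of $p\in[1,\infty)$ for which
$\widehat\mu\in L^p(\RR^m)$ is empty, or is $[1,\infty)$, or is an open half-line $(p_0,\infty)$ with $p_0$ rational.
\end{corollary}

\noindent{\bf Proof.} Take $Y=\{1<|y|<2\}$ and $I(t,y)=\widehat\mu(ty/|y|)$. If $\|I(t,\cdot)\|_{L^1(Y)}$ decays faster
than every power of $t$, then $\widehat\mu\in L^1\cap L^\infty$. Otherwise Theorem \ref{general} gives the asymptotics of the
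spherical means of $|\widehat\mu|^p$. As $G_0$ has positive mean and $b(p)\geq0$, we find that $\widehat\mu\in L^p$ if and only
if $p\,a(p)+m<0$. This is a finite system of strict linear inequalities in $p$ with rational coefficients. Since
$\widehat\mu$ is bounded, the set of solutions is empty or a half-line.\hfill$\square$
\medskip

\noindent{\bf Remark.} If $X$ is a cube, $g=1$ and $\Psi$ is a list of distinct non-constant monomials,
$\int|\widehat\mu|^p$ is the singular integral of the multidimensional Tarry problem (see \cite{ACK,BGZZ}). Its
convergence exponent is thus always rational, and the integral diverges at that exponent.

\section{Powers of real-analytic functions on $\TT^d$}

\subsection{General results}

\noindent{\bf Proof of Theorem \ref{main}.} We may assume that $\rho=1$. Put $c_n(k)=\widehat{F^n}(k)$. Unitary
triangularization gives $|c_n(k)|\leq\sup|F^n|\lesssim n^{r-1}$. Since $F$ extends holomorphically to a neighbourhood of
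$\TT^d$, we also have $|c_n(k)|\leq e^{Cn-\delta|k|}$ for some $\delta>0$. Fix $D$ so large that
$\sum_{|k|\geq Dn/2}|c_n(k)|\lesssim e^{-n}$. Then, using $\|F^n\|_A\geq\sup|F^n|\geq1$ and H\"older's inequality,
\begin{equation}\label{apriori}
\|F^n\|_A\lesssim n^{d+r},\qquad\|F^n\|_{A_p}\gtrsim n^{-d}.
\end{equation}

\noindent\emph{Step 1: real exponents and real frequencies.} Given $\theta_0$, choose a circle $|z|=\varrho$, with
$0<\varrho<1/2$, and a half-line from $0$, neither of which contains a non-zero eigenvalue of $F(\theta_0)$. For $\theta$
near $\theta_0$, define $\Pi(\theta)$ and $\Lambda(\theta)$ by applying the holomorphic functional calculus of $F(\theta)$ to
${\bf 1}_{|z|>\varrho}$ and $-{\bf 1}_{|z|>\varrho}\log z$, the logarithm being cut along the half-line. These matrices are
real-analytic in $\theta$, the eigenvalues of $\Lambda$ have non-negative real parts, and
\[
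\Pi F^n=\Pi e^{-n\Lambda},\qquad(1-\Pi)F^n=\frac1{2\pi i}\int_{|z|=\varrho}z^n(z-F)^{-1}\,dz .
\]
The last expression is $O(2^{-n})$, and so is each of its derivatives.

Let $k_0=3d+r+1$. Choose finitely many piecewise polynomial functions $\chi_j\in C_c^{k_0}(\RR^d)$ whose periodizations add up
to $1$, each supported in a cube near which such a pair $\Pi_j,\Lambda_j$ is defined. Tensor products of B-splines with a small
mesh have these properties. For $t\geq0$ and $x\in\RR^d$, put
\[
m_t=\sum_j\chi_j\Pi_je^{-t\Lambda_j},\qquad
K_t(x)=(2\pi)^{-d}\int_{\RR^d}m_t(\theta)e^{-ix\cdot\theta}\,d\theta .
\]
The periodization of $m_n$ differs from $F^n$ by $O(2^{-n})$ in $C^{k_0}$, so
\begin{equation}\label{sample}
\sum_k|K_n(k)-c_n(k)|\lesssim2^{-n}.
\end{equation}
For $0\leq s\leq1$ we have $m_{n+s}=m_sF^n$, and hence
\begin{equation}\label{conv}
K_{n+s}(x)=\sum_kK_s(x-k)\,c_n(k),\qquad|K_s(x)|+|\nabla K_s(x)|\lesssim(1+|x|)^{-k_0}.
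\end{equation}
With $t=n+s$, it follows that
\begin{equation}\label{tail}
\|K_t\|_{L^p(\RR^d)}\lesssim\|F^n\|_{A_p},\qquad
\|K_t\|_{L^p(|x|\geq Dt)}\lesssim t^{d+r}t^{d-k_0}=o\big(\|F^n\|_{A_p}\big).
\end{equation}
The first estimate is Young's inequality on each coset of $\ZZ^d$. For the second, split the sum in (\ref{conv}) at
$|k|=Dn/2$ and use (\ref{apriori}).

Put $Y=\{y\in\RR^d:|y|<D\}$ and $I(t,y)=K_t(ty)$. This is a Laplace integral. Indeed, list the eigenvalues
$\lambda_0,\dots,\lambda_{r-1}$ of $\Lambda=\Lambda_j(\theta)$ with multiplicity, in lexicographic order. They are bounded
subanalytic functions on the support of $\chi_j$. Newton's interpolation formula, with the Hermite-Genocchi expression for
divided differences, reads
\[
e^{-t\Lambda}=\sum_{l=0}^{r-1}(-t)^l(\Lambda-\lambda_0)\cdots(\Lambda-\lambda_{l-1})
\int e^{-t(\tau_0\lambda_0+\dots+\tau_l\lambda_l)}\,d\tau_1\cdots d\tau_l,
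\]
the integral being over the simplex $\tau_i\geq0$, $\tau_0+\dots+\tau_l=1$.
\smallskip

\noindent\emph{Step 2: from integrals to sums.} Let $v\in V=[-\frac12,\frac12]^d$. By (\ref{conv}),
$\sum_k|K_0(k+v)-K_0(k)|\lesssim|v|$. Young's inequality, (\ref{sample}) and (\ref{apriori}) then give, uniformly in $v$,
\[
\sum_k|K_n(k+v)|^p=\big(1+O(|v|)+o(1)\big)\|F^n\|_{A_p}^p .
\]
Given $\eta>0$, let $\omega\geq0$ be a $\ZZ^d$-periodic Fej\'er kernel with $\int_V\omega=1$ and
$\int_V|v|\,\omega(v)\,dv\leq\eta$. We integrate against $\omega$ and discard the region $|x|\geq Dn$ by (\ref{tail}):
\begin{equation}\label{fejer}
n^d\int_Y|I(n,y)|^p\,\omega(ny)\,dy=\big(1+O(\eta)+o(1)\big)\|F^n\|_{A_p}^p .
\end{equation}
For $p=1$ and one small $\eta$, this shows that $\|I(n,\cdot)\|_{L^1(Y)}\gtrsim n^{-d}$. So Theorem \ref{general} applies,
with $N=d+2$. Let $a(p)-d/p$ and $b(p)$ be the exponents it provides, and put $W(t)=t^{a(p)}(\log t)^{b(p)}$.

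Since $\omega$ is a trigonometric polynomial, the left side of (\ref{fejer}), divided by $W(n)^p$, is asymptotically almost
periodic. In particular $\|F^n\|_{A_p}/W(n)$ is bounded. Letting $\eta\to0$, we obtain (\ref{law}) with an almost periodic
sequence $G\geq0$.
\smallskip

\noindent\emph{Step 3: $G$ is bounded away from zero.} If $G\equiv0$, the first estimate in (\ref{tail}) would give
$t^{d/p}\|I(t,\cdot)\|_{L^p(Y)}=o(W(t))$ for real $t$, contradicting $G_0\not\equiv0$. So there are $c>0$ and $j_0$ such that every
interval of length $j_0$ contains a point where $G\geq c$. The inequality
$\|F^{n+j}\|_{A_p}\leq\|F^j\|_A\|F^n\|_{A_p}$ gives $G(n+j)\leq\|F^j\|_A\,G(n)+o(1)$, and by almost periodicity the term $o(1)$ may
be dropped. Hence $G(n)\geq c/\sup_{0\leq j\leq j_0}\|F^j\|_A$ for every $n$. This proves (i).

For (ii), add a real constant to $P$ so that $\rho=1$, and take $\Pi_j=1$ and $\Lambda_j=P$. The whole argument is then valid for
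real $n$ and $j$.\hfill$\square$
\medskip

For the rest of this section $f$ is scalar, with $\|f\|_\infty=1$, and we write $a=a(1)$, $b=b(1)$. The inequalities
$1\leq\|f^n\|_A\lesssim\|f^n\|_{L^2}^{1/2}\|f^n\|_{H^d}^{1/2}\lesssim n^{d/2}$, where $H^d$ is the Sobolev space, show that
$0\leq a\leq d/2$.

\begin{theorem}\label{finite}
For trigonometric polynomials of bounded degree on $\TT^d$, only finitely many pairs $(a,b)$ occur.
\end{theorem}

\noindent{\bf Proof.} By Bernstein's inequality, the $\chi_j$ can be chosen independently of $f$, so that $f$ varies by at most
$1/8$ near each supporting cube. If $|f|\geq1/4$ at the centre $\theta_j$ of the cube, take $\Pi_j=1$ and
$\Lambda_j=-\log f(\theta_j)-\log(f/f(\theta_j))$, with principal values. Otherwise take $\Pi_j=\Lambda_j=0$. These data are
subanalytic jointly in $\theta$ and the coefficients of $f$, and $D$ and $N$ can be fixed. So the functions $M$ in the proof of
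Theorem \ref{general} form a constructible family. By Lemma \ref{constr}(iii), the integer $b$ and the denominator of $a$ are
bounded. Since $0\leq a\leq d/2$, the result follows.\hfill$\square$
\medskip

The factor $G$ disappears under the spectral hypothesis of the Katznelson-Tzafriri theorem \cite{KT}, although the powers
need not be bounded here.

\begin{proposition}\label{constant}
If $f$ takes only one value of modulus $1$, then $G$ is constant, so that
$\|f^n\|_{A_p}\sim C\,n^{a(p)}(\log n)^{b(p)}$ with $C>0$. This is the case if $f\geq0$, or if $|f|$ has a single maximum point.
\end{proposition}

\noindent{\bf Proof.} We may assume that this value is $1$. The numbers
\[
\delta_i=\limsup_{n\to\infty}\|(f-1)^if^n\|_{A_p}/W(n)
\]
are finite. Let $\psi\in C_c^\infty(\CC)$ equal $1$ near $0$, and put $\psi_\eta=\psi((f-1)/\eta)$. The function
$(f-1)^{d+1}\psi_\eta$ has norm $O(\eta)$ in $C^d$, hence in $A$. The norm of $(1-\psi_\eta)f^n$ in $A$ decays exponentially.
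Therefore $\delta_i=0$ for $i>d$.

Let $i$ be the largest index with $\delta_i>0$. Expanding $f^j=(1+(f-1))^j$ gives
$\sup G\geq\binom ji\delta_i-O(j^{i-1})$ as $j\to\infty$, which forces $i=0$. So $\delta_1=0$, and
$G(n+1)=G(n)$.\hfill$\square$
\medskip

The same proof, with $e^{-sP}-1$ in place of $f-1$ for each $s>0$, applies to $e^{-tP}$ when $P$ is scalar and constant on the set
where $\re P$ is smallest.

\subsection{Some specific examples}

\noindent{\bf 1. Every rational $a\in[0,d/2]$ occurs.} For $2\leq j\leq2k$, Hedstrom's result (b) gives the exponent
$\frac12(1-\frac j{2k})$ for $g(\theta)=\exp\big(i\sin^j\theta-(1-\cos\theta)^k\big)$. By (c), the exponent of
$g=e^{i\cos\theta}$ is $\frac12$. Now take $f(\theta)=g(\theta_1)\cdots g(\theta_d)$.
\medskip

\noindent{\bf 2. The logarithm occurs in two variables.} Let $P=(1-\cos\theta_1)(1-\cos\theta_2)$. Split $e^{-tP}$ smoothly
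into the pieces $|\theta_1|\asymp2^{-j}$, for $2^j\leq\sqrt t$, and one piece $|\theta_1|\lesssim t^{-1/2}$. After a fixed cut-off
in $\theta_2$ and the substitution $\theta=(2^{-j}x_1,2^jt^{-1/2}x_2)$, these pieces are bounded in the Schwartz class. So
$\|e^{-tP}\|_A\lesssim\log t$.

The norms are unbounded. Otherwise $e^{-x_1^2x_2^2/4}=\lim e^{-tP(t^{-1/4}x)}$ would be a Fourier-Stieltjes transform, whereas it
is not uniformly continuous. Theorem \ref{main} leaves only the possibility $(a,b)=(0,1)$, and Proposition \ref{constant} gives
$\|e^{-tP}\|_A\sim C\log t$.
\medskip

\noindent{\bf 3. $G$ need not be periodic.} Let $f(\theta)=\cos^4(\theta/2)+e^{2i\lambda}\sin^4(\theta/2)$, with $\lambda$ real.
The Gaussian approximation at the two maximum points $0$ and $\pi$ gives
\[
\widehat{f^n}(k)=(2\pi n)^{-1/2}e^{-k^2/2n}\big(1+(-1)^ke^{2in\lambda}\big)
\]
up to an error which tends to $0$ in $\ell^1$. Hence $a=b=0$ and $G(n)=|\cos n\lambda|+|\sin n\lambda|$.
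\medskip

\noindent{\bf 4. Smoothness is not enough.} Let $f=\exp\big(i\cos\theta-e^{-1/(1-\cos\theta)}\big)\in C^\infty(\TT)$. Then
$\|f^n\|_{L^2}^2\gtrsim(\log n)^{-1/2}$. Van der Corput's lemma on $[-1,1]$ gives $|\widehat{f^n}(k)|\lesssim n^{-1/2}$, the rest of
the circle being negligible. So $\|f^n\|_A\gtrsim(n/\log n)^{1/2}$. On the other hand,
$\|f^n\|_A\lesssim\|f^n\|_{L^2}^{1/2}\|f^n\|_{H^1}^{1/2}=o(\sqrt n)$. No law of the form (\ref{law}), with $b\geq0$, is compatible with
both bounds.

\section{Composition operators on $\cA^+$}

Let $\CC_\tau=\{\re s>\tau\}$. For a positive sequence $w$, let $\cA^+_w$ be the space of Dirichlet series with
$\sum|a_n|w_n<\infty$. Theorem \ref{main} determines the spaces of this kind which a given $C_\phi$ sends into $\cA^+$.

\begin{theorem}\label{dirichlet}
Let $\phi(s)=c_0s+\varphi(s)$ be non-constant, with $c_0\in\NN_0$. Suppose that the Dirichlet series $\varphi$ involves only $d$
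primes and converges absolutely in $\CC_{-\delta}$ for some $\delta>0$; any Dirichlet polynomial qualifies. Put
$\sigma=\inf_{\CC_0}\re\varphi$. Then
\[
\|n^{-\phi}\|_{\cA^+}=\big(G(\log n)+o(1)\big)\,w_n^\phi,\qquad w_n^\phi=n^{-\sigma}(\log n)^a(\log\log n)^b,
\]
where $a\in[0,d/2]$ is rational, $b\in\NN_0$, and $G$ is almost periodic with $\inf G>0$. Moreover:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $C_\phi$, defined on Dirichlet polynomials, extends to a bounded operator $\cA^+_w\to\cA^+$ if and only if $w_n^\phi=O(w_n)$;
\item this operator is compact if and only if $w_n^\phi=o(w_n)$.
\end{enumerate}
\end{theorem}

\noindent{\bf Proof.} The Bohr lift of $\varphi$ is holomorphic near the closed polydisk, so the function $P$ in (\ref{bohr}) is
real-analytic. By Kronecker's theorem and the maximum principle, $\min\re P=\sigma$. The formula now follows from Theorem
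\ref{main}(ii). The norm of $C_\phi$ is $\sup_n\|n^{-\phi}\|_{\cA^+}/w_n$, which proves (i).

For (ii) we argue as in \cite{BFLQ}. If $w_n^\phi=o(w_n)$, the finite-rank truncations of $C_\phi$ converge in norm. Conversely, if
$C_\phi$ is compact, then $w_n\gtrsim n^{-\sigma}$ by (i). By the open mapping theorem $\re\phi>\sigma$ on $\CC_0$, so
$n^{-\phi}/w_n\to0$ pointwise there. Being relatively compact in $\cA^+$, this sequence tends to $0$ in norm.\hfill$\square$
\medskip

\noindent{\bf Remark.} The restriction to finitely many primes cannot be dropped. Let $\psi(z)=3+4z+z^2$, the polynomial used in
\cite{BFLQ} to produce an unbounded composition operator. By (b) and Proposition \ref{constant},
$\|e^{-t\psi}\|_A\sim Ct^{1/8}$. The series $\varphi(s)=\sum_je^{-p_j}\psi(p_j^{-s})$, taken over all primes, converges absolutely
in the whole plane, and $\sigma=0$. The norm of $n^{-\varphi}$ is the product of the norms of its one-variable factors, each of which
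is at least $1$. So it grows faster than every power of $\log n$.

\section{Concluding remarks and questions}

By (\ref{linear}) and (\ref{fejer}), the order of $\|F^n\|_{A_p}$ is that of $n^{d/p}\|h_N(n,\cdot,\cdot)\|_{L^p}$, where $h_N$ is
the explicit non-oscillatory integral of Lemma \ref{reverse}. The exponents can be read from a rectilinearization of this function.
Three questions are left open.

\begin{enumerate}
\renewcommand{\labelenumi}{\alph{enumi})}
\item Is there a direct formula for the exponents? Let $f$ be scalar and real-analytic with $\|f\|_\infty=1$, and let $H$ be the Hessian
matrix of $\log f$. A formal use of stationary phase suggests
\[
\|f^n\|_A\asymp\int_{\{|f|>1/2\}}|f|^n\det\big({\rm Id}+n^2H^*H\big)^{1/4}\,d\theta .
\]
This agrees with (b), (d) and Example 2, but we have no proof of it.
\item For scalar $f$, is it always true that $b\leq d-1$?
\item Do the frequencies of $G$ lie in a finitely generated group?
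\end{enumerate}

\end{document}
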